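\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\area}{area}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Self-similar tilings with rotations]{Self-similar tilings with rotations: germs and expansion constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Thurston proved that the expansion constant of a self-similar tiling of the plane is a complex Perron number, provided that tiles of the same type are translates. Kenyon left open what happens when they are only congruent, as in the pinwheel tiling. We show that $\lambda$, with $|\lambda|>1$, is the expansion of such a tiling if and only if it is algebraic, $|\lambda|^2$ is a Perron number, and every conjugate of $\lambda$ over $\Q(|\lambda|^2)$ other than $\lambda$ and $\bar\lambda$ is real and of modulus greater than one. The tiles can always be taken to be polygons.
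\end{abstract}

\maketitle

\section*{Introduction}

In \cite{Thu} Thurston showed that the expansion $\lambda\in\C$ of a self-similar tiling of the plane is a complex Perron number: an algebraic integer larger in modulus than all its conjugates other than $\lambda$ and $\bar\lambda$. The one-dimensional theory is due to Lind \cite{Lin}. Kenyon and Solomyak \cite{KS} and Kwapisz \cite{Kwa} extended Thurston's condition to all dimensions, and Kenyon \cite{Ken} addressed the converse in the plane (see the introduction of \cite{KS} for a gap in that argument).

In all of this work, tiles of the same type are translates of one another. That excludes the pinwheel tiling \cite{Rad} and its relatives \cite{Fre,Sad}, whose tiles occur in infinitely many orientations. Kenyon defined the wider class of \emph{isometry-self-similar} tilings and recorded that the characterization of expansions is unknown for it \cite[Section 1, Remark 3]{Ken}. He treated the still wider class based on similarities in \cite{KenSim}. For isometries we know of no earlier characterization, only of families of examples and of the volume argument showing that $|\lambda|^2$ is a Perron number, that is, a real algebraic integer exceeding the moduli of its other conjugates. Our main result settles the problem. As in \cite{Ken}, tilings are quasiperiodic, and so have finite local complexity.

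\begin{theorem}\label{Main}
Let $\lambda\in\C$ with $|\lambda|>1$. There is an isometry-self-similar tiling of the plane with expansion $\lambda$ if and only if
\begin{enumerate}
\item $\lambda$ is algebraic and $|\lambda|^2$ is a Perron number, and
\item every conjugate $\mu\notin\{\lambda,\bar\lambda\}$ of $\lambda$ over $\Q(|\lambda|^2)$ is real and satisfies $|\mu|>1$.
\end{enumerate}
In that case there is such a tiling by polygons.
\end{theorem}

For instance, $\sqrt2$ and $(6+8i)/5$ are expansions, although neither is a complex Perron number, and $2e^{2\pi i/5}$ is not an expansion. If $|\lambda|=2$, then $\lambda+\bar\lambda$ can equal $2-\sqrt5$. It cannot equal $2-\sqrt2$, which gives non-real conjugates, or $3-\sqrt5$, which gives a real conjugate in $(0,1)$.

Our groupoid of germs follows the work of Deeley and Yashinski \cite{DY} on Wieler solenoids, a class that includes translational substitution tiling spaces. They identify two points only when their \emph{germs} agree. This gives an \'etale groupoid $G_0$ with a compact, possibly non-Hausdorff, quotient. The dynamics becomes a chain $G_0\subset G_1\subset\cdots$ of isomorphic groupoids, and it acts on traces by summing over preimages. We use an analogous chain to define matchings between tiles. For necessity, an arrow of $G_0$ has a linear part, so a similar sum, over the subtiles of a tile, can be weighted by Galois conjugates of linear parts. The weighted sums yield condition (2). For sufficiency, we may subdivide a polygon into infinitely many pieces, as long as the subdivision repeats under scaling at each vertex.

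Other ideas are borrowed as well. Rounding in the Minkowski embedding and planting a central tile come from \cite{Ken,Lin,Thu}. The conjugates in (2) are not contracted relative to $\lambda$, so rounding errors there must be removed by other means. For this we use area-preserving laminates, as in convex integration \cite{MS}. Lemma \ref{Integral} is an integral of Young's type (compare \cite{Zus}), Proposition \ref{Modulus} was suggested by Kesten's tail estimate \cite{Kes}, and Lemma \ref{Filling} is an elementary relative of the fillings in \cite{All}.

The paper is arranged as follows. Section 1 contains the definitions and Section 2 proves necessity. Sections 3 and 4 prepare the arithmetic and the analysis for the converse. In Section 5 we find a finite family of polygons that is closed under subdivision, and in Section 6 we assemble the tiling. Throughout, $\beta=|\lambda|^2$ and $k=\Q(\beta)$.

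\section{Tilings and their germs}

A tile is a compact subset of $\C$ that is the closure of its non-empty interior. A tiling is a cover of $\C$ by tiles with disjoint interiors, and a patch is a finite set of its tiles.

\begin{definition}
Suppose a tiling comes with a family of \emph{type-preserving} isometries between its tiles, which contains the identities, is closed under composition and inversion, and has finitely many orbits. It is \emph{isometry-self-similar with expansion $\lambda$} if
\begin{enumerate}
\item $\lambda X$ is a union of tiles for each tile $X$;
\item if $g:X\to Y$ is type-preserving, then so is $\lambda g\lambda^{-1}$ on each tile of $\lambda X$;
\item for every $r$ there is $r'$ such that each patch of diameter at most $r$ has a copy in each ball of radius $r'$, under an isometry that preserves types.
\end{enumerate}
\end{definition}

Fix such a tiling. Condition (3) also holds for orientation-preserving copies. Indeed, either a patch has no mirror copy, or we can apply (3) to its union with a mirror copy. From now on all similarities preserve orientation. We call $\lambda^{-j}X$ a tile of \emph{level} $j\in\Z$. The tiles of level $j+1$ in it are its \emph{children}.

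Let $\Delta$ be the barycentric subdivision of the Delaunay complex of the set of centroids of tiles. Let $(\chi_X)$ be the partition of unity obtained by normalizing the functions $\max(0,1-\operatorname{dist}(\cdot,X))$. Rescaling gives $\chi_X$ at every level. Fix $R>2$ so large that the tiles meeting $\bar B(x,R)$ determine $\Delta$ and the $\chi_X$ on $B(x,2)$.

\begin{definition}
Let $G_0$ be the groupoid of germs $(g,x)$ of isometries that carry the tiles meeting $\bar B(x,R)$ onto those meeting $\bar B(gx,R)$, preserving types. A \emph{matching} from a tile $X$ of level $i$ to a tile $Y$ of level $j$ is a similarity $g$ with $gX=Y$ such that all germs of $\lambda^jg\lambda^{-i}$ on $\lambda^iX$ lie in $G_0$.
\end{definition}

As in \cite{DY}, the groupoids $G_j=\lambda^{-j}G_0\lambda^j$ increase with $j$. Thus a matching restricts to matchings of children. Multiplication by $\lambda$ is itself a matching. By (3), the following hold:
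\begin{itemize}
\item matchings divide the tiles of all levels into finitely many \emph{classes};
\item every tile contains tiles of all classes at all sufficiently deep levels;
\item any finite set of tiles is matched, by one isometry, into a single tile.
\end{itemize}
Hence the matrix counting children by class is primitive. The number of tiles of level $n$ in a fixed tile is comparable to $\beta^n$, so the leading eigenvalue is $\beta$. In particular, $\beta$ is a Perron number.

\section{Galois conjugates of a tiling}

Fix a field automorphism $\sigma$ of $\C$ with $\sigma(\beta)=\beta$. If $g(z)=az+t$ is a matching, then $|a|^2\in\beta^\Z$, so $\sigma(a)\sigma(\bar a)=|a|^2$. Put
\[
g^\sigma(y_1,y_2)=(\sigma(a)y_1+\sigma(t),\ \sigma(\bar a)y_2+\sigma(\bar t)).
\]
Let $F_n=(F_n^1,F_n^2):\C\to\C^2$ be affine on the triangles of $\lambda^{-n}\Delta$, with value $(\sigma(v),\sigma(\bar v))$ at each vertex $v$. Near a matched tile these maps intertwine $g$ with $g^\sigma$, after the appropriate shift of $n$.

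Choose a \emph{model} of level $0$ in each class. Set $b(Y)=|\sigma(a)|$, where $a$ is the linear part of a matching from a model to $Y$. This is well defined because self-matchings have finite order. Suppose $Y$ has level $n$ and centroid $z_Y$. By finite local complexity, within distance $O(|\lambda|^{-n})$ of $Y$ we have
\begin{equation}\label{local}
|F^1_m-\sigma(z_Y)|\le Cb(Y),\qquad |dF^1_m|\le C|\lambda|^nb(Y)\qquad(m=n,n+1).
\end{equation}
The same holds for $F^2_m$, with $\bar z_Y$ and $\beta^{-n}/b(Y)$ in place of $z_Y$ and $b(Y)$.

For $t\in\R$ let $P(t)$ be the spectral radius of the operator
\[
(\mathcal L_th)(X)=\beta^{-1}\sum_{Y\text{ child of }X}b(Y)^th(Y)\qquad(X\text{ a model})
\]
on functions of the class. By Perron--Frobenius theory, $\log P$ is convex and analytic, and $P(0)=1$. If $Y$ lies $n$ levels below $X$ and is its image under a matching with linear part $a$, then
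\begin{equation}\label{cycle}
\beta^{-n}|\sigma(a)|^t\le P(t)^n .
\end{equation}

Let $\partial_nX$ be the set of tiles of level $n$ in $X$ at distance at most $R|\lambda|^{-n}$ from $\partial X$. We call these tiles \emph{peripheral} in $X$.

\begin{lemma}\label{Peripheral}
There is a continuous function $P_\partial<P$ with the following property. If $X$ has level $0$, $0\le i\le n$, and $Y_i$ is the ancestor of $Y$ of level $i$, then
\[
\sum_{Y\in\partial_nX}\beta^{-n}b(Y_i)^t\le C_t\,P_\partial(t)^iP_\partial(0)^{n-i}.
\]
In particular, boundaries of tiles have area zero.
\end{lemma}
\begin{proof}
If $Y$ is peripheral in $X$, then every tile in the chain from $X$ to $Y$ is peripheral in all the earlier ones. Choose $n_0$ such that each model has a non-peripheral descendant of level $n_0$. Deleting all non-peripheral terms from $\mathcal L_t^{n_0}$ strictly lowers its spectral radius, by primitivity. Take for $P_\partial(t)$ the average of $P(t)$ and the $n_0$-th root of the new spectral radius.
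\end{proof}

\begin{lemma}\label{Additive}
Let $m$ be a function on the tiles of all levels. Suppose $m(gX)=\chi(a)m(X)$ for each matching $g$ with linear part $a$, where $|\chi(a)|=|a|^2$. Suppose also that $m$ is either additive over children, or non-negative and subadditive. Then $m$ is a constant multiple of area. If $m\ne0$, then $\chi(a)=|a|^2$ for all matchings.
\end{lemma}
\begin{proof}
The ratio $|m|/\area$ depends only on the class, and is at most its average over the children. By primitivity it is constant. Equality in the triangle inequality then shows that $m/\area$ is constant on the descendants of any tile. Any two tiles are matched by one isometry into a common tile, so $m/\area$ is constant.
\end{proof}

Call a smooth $2$-form on $\C^2$ \emph{mixed} if each of its terms involves one differential from each factor.

\begin{lemma}\label{Integral}
Let $\omega$ be closed, mixed and bounded. Put $\chi_{X,n}=\sum\chi_Y$, the sum being over tiles $Y\subset X$ of level $n$, and put $\langle X,\omega\rangle_n=\int\chi_{X,n}F_n^*\omega$. Then
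\begin{equation}\label{step}
|\langle X,\omega\rangle_{n+1}-\langle X,\omega\rangle_n|\le C\sum_{Y\in\partial_nX}\beta^{-n}\sup\{|\omega_y|:|y_1-\sigma(z_Y)|\le Cb(Y)\}.
\end{equation}
The limit $\langle X,\omega\rangle$ exists, is additive over children, and satisfies $\langle gX,\omega\rangle=\langle X,(g^\sigma)^*\omega\rangle$ for matchings $g$. Moreover, $\langle X,dy_1\wedge dy_2\rangle=\kappa\area(X)$ with $\kappa\ne0$.
\end{lemma}
\begin{proof}
The linear homotopy $H_t$ from $F_n$ to $F_{n+1}$ gives $F_{n+1}^*\omega-F_n^*\omega=d\eta$, where $\eta=\int_0^1\omega_{H_t}(F_{n+1}-F_n,dH_t)\,dt$. The difference in \eqref{step} is therefore
\[
\int(\chi_{X,n+1}-\chi_{X,n})F_{n+1}^*\omega-\int d\chi_{X,n}\wedge\eta .
\]
Both integrands are supported near peripheral tiles. Since $\omega$ is mixed, the factors $b(Y)$ and $\beta^{-n}/b(Y)$ from \eqref{local} occur once each. This gives \eqref{step}. Convergence follows from $P_\partial(0)<1$. Additivity and equivariance already hold before passing to the limit.

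By Lemma \ref{Additive}, it remains to show that $\langle X,dy_1\wedge dy_2\rangle\ne0$. Over a triangle, the integral of $dF_n^1\wedge dF_n^2$ is $\sigma$ applied to the integral of $dz\wedge d\bar z$. Share each triangle of $\Delta$ equally among the tiles containing its centroid. Let $\alpha_j$ be the resulting integral of $dz\wedge d\bar z$ for a tile of class $j$. The number of tiles of class $j$ and level $n$ in $X$ is asymptotic to $c_X\beta^n\nu_j$, where $c_X>0$ and $\nu$ is a positive eigenvector with entries in $k$. Hence $\langle X,dy_1\wedge dy_2\rangle=c_X\sigma(\sum_j\nu_j\alpha_j)$. The sum is a positive multiple of $-i$, so it is not zero.
\end{proof}

\begin{proposition}\label{Modulus}
We have $|\sigma(\lambda)|\ge1$.
\end{proposition}
\begin{proof}
For $\theta\in(\R/2\pi\Z)^2$ put $\pi_\theta(y)=(\operatorname{Re}e^{i\theta_1}y_1,\operatorname{Re}e^{i\theta_2}y_2)\in\R^2$. The functional $\phi\mapsto\langle X,\pi_\theta^*(\phi\,d\xi_1\wedge d\xi_2)\rangle_n$ is an absolutely continuous signed measure on $\R^2$. By \eqref{step}, these measures converge in total variation to an absolutely continuous measure $w_{X,\theta}$.

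Matchings shift $\theta$ and act on $\R^2$ by diagonal affine maps. So Lemma \ref{Additive} applies to the subadditive function $X\mapsto\int\|w_{X,\theta}\|\,d\theta$. This function is thus a multiple of area, and the multiple is positive because $\kappa\ne0$. In particular it is additive. Hence there is no cancellation: for almost all $\theta$,
\[
|w_{X,\theta}|=\sum_{Y\text{ child of }X}|w_{Y,\theta}|.
\]
For $t>0$ define
\[
M_t(X)=\int\inf_{c\in\R}\int|\xi_1-c|^t\,d|w_{X,\theta}|\,d\theta\in(0,\infty].
\]
The absence of cancellation gives $M_t\ge\mathcal L_tM_t$ on models. So $P(t)\le1$ whenever $M_t$ is finite.

For $Y$ of level $n$ in a model $X$, \eqref{local} gives $|\sigma(z_Y)|\le C\sum_{i\le n}b(Y_i)$. By \eqref{step} and Lemma \ref{Peripheral},
\[
M_t(X)\le C_t\sum_{n\ge0}(n+1)^t\sum_{i\le n}P_\partial(t)^iP_\partial(0)^{n-i}.
\]
Thus $P_\partial(t)<1$ implies $P(t)\le1$. Since $P_\partial<P$, the set $\{t\ge0:P(t)\le1\}$ is open as well as closed in $[0,\infty)$. It contains $0$, so it is all of $[0,\infty)$.

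Sending $X$ to the parent of $\lambda^{-1}X$ is a self-map of the finite set of tiles of level $0$ containing the origin. A periodic point gives $\lambda^{-n}X\subset X$ for some $n\ge1$. Now let $t\to\infty$ in \eqref{cycle}.
\end{proof}

\begin{proposition}\label{Three}
One of the following holds simultaneously for the linear parts $a$ of all matchings: $\sigma(a)\in\R$, or $\sigma(a)=a$, or $\sigma(a)=\bar a$.
\end{proposition}
\begin{proof}
Suppose the first alternative fails. Lemma \ref{Additive}, with $\chi(a)=\overline{\sigma(a)}\sigma(\bar a)$, gives $\langle X,d\bar y_1\wedge dy_2\rangle=0$ for all $X$. Replacing $\sigma$ by $z\mapsto\sigma(\bar z)$ replaces $P(t)$ by $\beta^{-t}P(-t)$, so we may assume
\begin{equation}\label{drift}
(\log P)'(0)\le-\tfrac12\log\beta .
\end{equation}
Let $Y_n(x)$ be the tile of level $n$ containing $x$, which is unique for almost all $x$. Since $P(t)<1$ for small $t>0$, the numbers $b(Y_n(x))$ decay exponentially for almost all $x$. By \eqref{local}, $F_n^1$ converges almost everywhere to a function $f$. Let $\nu_X$ be the image under $f$ of Lebesgue measure on $X$.

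We claim that, for smooth $\psi:\C\to\C$ with bounded derivatives,
\begin{equation}\label{chain}
\langle X,d\psi(y_1)\wedge dy_2\rangle=\kappa\int\partial\psi\,d\nu_X .
\end{equation}
Split $X$ into tiles $Y$ of level $n$, and on each $Y$ freeze the coefficients of the form at $\sigma(z_Y)$. The frozen form contributes $\kappa\,\partial\psi(\sigma(z_Y))\area(Y)$. Pull the remainder back to the model and apply \eqref{step}. The error is at most $\beta^{-n}e(b(Y))$, where $e$ is bounded and, by dominated convergence, $e(b)\to0$ as $b\to0$. Letting $n\to\infty$ proves \eqref{chain}.

If $\psi$ is bounded, integration by parts bounds $\langle X,d\psi\wedge dy_2\rangle_n$ by $C^{n+1}\|\psi\|_\infty$. Therefore
\[
\Big|\int\partial\psi\,d\nu_X\Big|\le C^{n+1}\|\psi\|_\infty+CP_\partial(0)^n\|\nabla\psi\|_\infty\qquad\text{for all }n\ge0.
\]
Let $S_j$ be a smooth Littlewood--Paley projection to frequencies of size $2^j$. If $\|\phi\|_\infty\le1$, then $S_j\phi=\partial\psi$ with $\|\psi\|_\infty\le C2^{-j}$ and $\|\nabla\psi\|_\infty\le C$. Taking $n$ to be a small multiple of $j$ gives $\|S_j\nu_X\|_1\le C2^{-\alpha j}$ for some $\alpha>0$. Also $\|S_j\nu_X\|_\infty\le C4^j$. By interpolation, $\nu_X$ has a density in $L^{1+t}$ for all small $t>0$.

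The function $X\mapsto\int\nu_X^{1+t}$ is superadditive. Its value on a child $Y$ of a model is $\beta^{-1-t}b(Y)^{-2t}$ times its value on the model of $Y$. Hence $\beta^{-t}P(-2t)\le1$ for small $t>0$. Convexity and \eqref{drift} give the opposite inequality. By analyticity, $P(t)=|\lambda|^{-t}$ for all real $t$.

Letting $t\to\pm\infty$ in \eqref{cycle} now gives $|\sigma(a)|=|a|$ for matchings from a tile to one of its descendants. The same then holds for any matching $Y\to Y'$. Indeed, we may assume that both tiles lie in one tile $X$, and restrict the matching to a descendant of $Y$ in the class of $X$. So $b(Y)=|\lambda|^{-n}$ at level $n$, and $f$ is Lipschitz by \eqref{local}.

Finally, apply Lemma \ref{Additive} to $\int_X\partial f$ and $\int_X\bar\partial f$, with $\chi(a)=\sigma(a)\bar a$ and $\chi(a)=\sigma(a)a$ respectively. They cannot both vanish on all tiles: then $f$ would be constant, whereas $\nu_X$ has a density. So the second or third alternative holds.
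\end{proof}

\begin{proof}[Proof of necessity in Theorem \ref{Main}]
We have seen that $\beta$ is a Perron number. If $\lambda$ were transcendental, some $\sigma$ fixing $\beta$ would send it outside $\R\cup\{\lambda,\bar\lambda\}$, contrary to Proposition \ref{Three}. Each conjugate $\mu$ of $\lambda$ over $k$ has the form $\sigma(\lambda)$, and $\mu\ne\pm1$. Propositions \ref{Modulus} and \ref{Three} give (2).
\end{proof}

Proposition \ref{Three} also gives a crystallographic restriction.

\begin{corollary}
If an isometry-self-similar tiling has a type-preserving rotational symmetry of order $n$, then $\cos(2\pi/n)\in\Q(|\lambda|^2)$.
\end{corollary}

\section{The conjugate planes}

From now on $\lambda$ satisfies (1) and (2) of Theorem \ref{Main}. Put $K=k(\lambda)$ if $\lambda\notin\R$, and $K=k(i\sqrt{|\lambda|})$ if $\lambda\in\R$. This non-real field contains $\lambda$ and is closed under complex conjugation. Apart from the identity and conjugation, its embeddings over $k$ are real. They come in pairs $z\mapsto\sigma(z),\sigma(\bar z)$. Let $\Sigma$, possibly empty, contain one from each pair. For $\sigma\in\Sigma$ we have $|\sigma(\lambda)|>1$ and $|\sigma(\bar\lambda)|>1$.

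Let $\cO$ be the ring of integers of $K$ and let $K_+=K\cap\R$. Fix $\iota\in K$ with $\bar\iota=-\iota\ne0$, and put $z\wedge w=(\bar zw-z\bar w)/\iota\in K_+$. This is a constant multiple of $\det(z,w)$. Define
\[
L_\sigma z=(c_\sigma\sigma(z),\sigma(\bar z))\in\R^2,
\]
with $c_\sigma$ chosen so that $\sigma(z\wedge w)$ is the same multiple of $\det(L_\sigma z,L_\sigma w)$. Let $\Omega(z,w)$ be the class of $z\wedge w$ in $K_+/k$. Separating the identity place of $k$ from the others gives
\[
V=K\otimes_\Q\R=\C\oplus(\R^2)^\Sigma\oplus V',\qquad Z=(K_+/k)\otimes_\Q\R=\R^\Sigma\oplus Z'.
\]
We write $v=(v_0,(v_\sigma),v')$ and fix norms. In suitable coordinates on $\R^\Sigma$,
\[
\Omega(v,w)_\sigma=\det(v_\sigma,w_\sigma)-\det(v_0,w_0).
\]
Thus $\Omega$ compares the area of a polygon with the areas of its conjugates. Note that $\beta$ acts as a scalar on the unprimed part of $V$. On $V'$ its eigenvalues have modulus less than $\beta$.

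\begin{example}
For $\lambda=\sqrt2$ we have $k=\Q$ and $K=\Q(i\sqrt[4]2)$. There is one conjugate plane, on which $\lambda$ acts as $-\sqrt2$, and $V'=0$.
\end{example}

Make $\cN=V\times Z$ a group by $(v,t)(w,u)=(v+w,t+u+\Omega(v,w))$. It is the direct product of its unprimed part and $\cN'=V'\times Z'$. A path is \emph{horizontal} if $dt=\Omega(v,dv)$ along it, and a map is horizontal if it takes segments to horizontal paths. If $M$ is the group generated by $\Omega(\cO,\cO)$, then $\Gamma=\cO\times M$ is a cocompact lattice in $\cN$. Let $\beta$ act by $(v,t)\mapsto(\beta v,\beta^2t)$. The lattices $\Gamma_j=\beta^{-j}\Gamma$ increase, and their union $\Gamma_\infty$ projects densely to the unprimed part.

The group $U=\{u\in\cO:u\bar u=1\}$ preserves $\cO$ and $\Omega$. It is cocompact in $V^1=\{y\in V:y\bar y=1\}$, as one sees by applying $y\mapsto y/\bar y$ to Dirichlet's unit theorem. Fix a compact set $\cY=\cY^{-1}\ni1$ with $U\cY=V^1$. Let $C_\cY\ge1$ bound the operator norms of its elements on each summand of $V$.

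\begin{lemma}\label{Rounding}
For every sufficiently large integer $p$, each $(v,t)\in\Gamma$ is a product $(e_1,0)\cdots(e_p,0)$ with $e_i\in\cO$ and $\|e_i-v/p\|\le C_p(1+\|v\|+\|t\|)^{1/2}$.
\end{lemma}
\begin{proof}
Write $v=pe+r$ with $e,r\in\cO$ and $r$ bounded. The steps $e+r,e,\dots,e$ give the right product up to a central error in $M$ of size $O(T)$, where $T=1+\|v\|+\|t\|$. An integer of size $O(T)$ has the form $n_1n_2+n_3$ with $n_i=O(\sqrt T)$. So the error is a sum of boundedly many terms $\Omega(x,y)$ with $x,y\in\cO$ of size $O(\sqrt T)$. Adding $x,\,-2x,\,x+y,\,-2y,\,y$ to five consecutive steps $e$ multiplies their product by $(0,-\Omega(x,y))$. Use one such block for each term.
\end{proof}

\begin{lemma}\label{Filling}
Every closed horizontal polygonal path in $\cN'$ bounds a horizontal disc that is piecewise affine in $V'$.
\end{lemma}
\begin{proof}
We may treat each place $\tau$ of $k$ separately. Its summand of $V'$ is a product of planes $\mathbb F_1^2,\dots,\mathbb F_n^2$, where $\mathbb F_i\supset k_\tau$ is $\R$ or $\C$. The components $\gamma_i$ of the path enclose the same signed area $a\in k_\tau$. We must fill it by triangles whose $n$ signed areas are equal and lie in $k_\tau$. If $n=1$, a cone will do. Otherwise consider based polygonal loops modulo such triangles.

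A parallelogram with sides in different factors has all its areas zero. So loops in different factors commute, and our loop equals $\gamma_1\cdots\gamma_n$. A product of conjugates of triangles of the same area $x\in k_\tau$, one in each factor, is trivial. Hence the class $[x]_i$ of such a conjugate in the $i$th factor depends only on $x$. Splitting a triangle gives $[x+y]_i=[x]_i[y]_i$.

If $\mathbb F_i=k_\tau$, coning shows that $\gamma_i=[a]_i$. This proves the assertion when all the fields equal $k_\tau$. If $\mathbb F_i=\C$ and $k_\tau=\R$, then $\operatorname{Im}\det$ is the difference of the area forms of two real planes. The case already proved fills $\gamma_i$ by triangles of real area, so again $\gamma_i=[a]_i$. In all cases the loop equals $[a]_1\cdots[a]_n$, which is trivial.
\end{proof}

A \emph{polygon} is the closure of a bounded connected open set whose boundary consists of finitely many segments, its edges. Holes and straight angles are allowed. A structure on a polygon or segment with its vertices removed is \emph{periodic} if, near each vertex, it is invariant under the homothety of ratio $\beta^{-1}$ about that vertex. Identifying germs by these homotheties gives a compact space. So periodic structures involve only finitely many choices, and local estimates for them are uniform.

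Fix a Lipschitz function $g:[0,1]\to[0,1]$ equal to $0$ near $0$ and to $1$ near $1$. Let $\cO_k=\cO\cap k$.

\begin{lemma}\label{Edge}
There is a finite set $W\ni1$ of positive elements of $\cO_k$ with the following property. For $w\in W$ and small $\epsilon>0$, the interval $(0,w)$ has a periodic, locally finite subdivision such that, for each subdivision point $\xi$ and some integer $j$ with $\beta^{-j}\asymp\epsilon\min(\xi,w-\xi)$,
\begin{enumerate}
\item $\xi\in\beta^{-j}\cO_k$, and the next interval has length in $\beta^{-j-1}W$;
\item $\tau(\beta^j\xi)-g(\xi/w)\tau(\beta^jw)=O(1)$ for all embeddings $\tau\ne\mathrm{id}$ of $k$.
\end{enumerate}
The implied constants depend only on $\beta$.
\end{lemma}
\begin{proof}
Put $j(x)=\lceil-\log_\beta(\epsilon\min(x,w-x))\rceil$. Choose a periodic sequence of real points $x$ with spacing comparable to $C\beta^{-j(x)}$, where $C$ is large in terms of $\beta$. Round $\beta^{j}\cdot(x,(g(x/w)\tau(w))_\tau)\in k\otimes\R$ to the lattice $\cO_k$, periodically, and divide by $\beta^j$. Since $|\tau(\beta)|<\beta$, the variation of $g$ over one interval has negligible effect as $\epsilon\to0$. So (2) holds, and $\beta^{j+1}$ times each gap is a positive element of $\cO_k$ whose conjugates are bounded independently of $w$. Let $W$ consist of $1$ and all positive elements obeying this bound.
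\end{proof}

A polygon is \emph{labelled} if its vertices lie in $\cO[1/\beta]$ and each edge has an orientation and a label $w\in W$. Once $\epsilon$ is fixed, Lemma \ref{Edge} subdivides each edge into labelled edges. This \emph{edge rule} commutes with all similarities.

\section{Area-preserving maps of polygons}

For $A\in SL_2(\R)$ let $s(A)$ be the scalar product of its two rows. It is unchanged by rotations of the source and by diagonal maps of determinant one of the target. Hence it is unchanged by the action of $U$ on maps from $\C$ to a conjugate plane. A bound on $|s(A)|$ bounds $A$ up to such diagonal maps.

Let $Q_A(x)$ be the product of the two coordinates of $Ax$. This quadratic form has trace $s(A)$ and determinant $-1/4$. Its two eigendirections are the \emph{axes} of $A$. If $e,n$ is an orthonormal basis and $R_t$ is the shear $e\mapsto e$, $n\mapsto n+te$, then
\begin{equation}\label{shear}
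s(AR_t)=s(A)+2tQ_A(e,n)+t^2Q_A(e).
\end{equation}
The linear term vanishes exactly when $e$ lies on an axis. The quadratic term has opposite signs on the two axes.

\begin{definition}
A continuous map $f$ from a polygon to $\R^2$ is \emph{tame} if it is smooth with Jacobian $1$ away from the vertices, affine near each open edge, homogeneous of degree one about each vertex in a neighbourhood of it, and $\det(f,df)-\det(x,dx)$ has a continuous primitive $S$. A \emph{lift} of a polygon with vertices in $K$ is a family $(f_\sigma)_{\sigma\in\Sigma}$ of tame maps with $f_\sigma(v)=L_\sigma v$ at each vertex. Its \emph{distortion} is $\sup|s(Df_\sigma)|$. Its \emph{edge distortion} is the same supremum taken over the open edges.
\end{definition}

A lift gives a horizontal map $x\mapsto(x,(f_\sigma(x)),(S_\sigma(x)))$ into the unprimed part of $\cN$.

We recall the use of generating functions. If $H$ is $C^{1,1}$ with $\|D^2H\|$ small, define a vector field $q$ by $dH=\det(q(m),dm)$. Then $m-q/2\mapsto m+q/2$ is an area-preserving homeomorphism $f$, with $S=2H+\det(m,q)$ and $\|Df-I\|=O(\|D^2H\|)$. Locally, every smooth area-preserving map with derivative near $I$ arises in this way.

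\begin{lemma}\label{Extension}
Suppose a polygon lies in $B(0,C_0)$, and each vertex is at distance at least $1/C_0$ from the other vertices and from the edges not containing it. For each edge $e$ let $f_e$ be an area-preserving affine map, with primitive $S_e$. Suppose the pairs $(f_e,S_e)$ agree at common vertices and have coefficients within $\delta$ of $(\mathrm{id},0)$.

If $\delta$ is small, there is a compactly supported area-preserving homeomorphism $f$ of the plane that is tame on both sides of the boundary, equals $f_e$ near the open edge $e$, and satisfies $\|Df-I\|\le C\delta$. The constants depend only on $C_0$.
\end{lemma}
\begin{proof}
The pair $(f_e,S_e)$ has a quadratic generating function $H_e$ with coefficients $O(\delta)$. The segments $\frac12(\mathrm{id}+f_e)(e)$ form a small perturbation of the boundary. Where two of them meet, the functions $H_e$ agree to first order.

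Choose compactly supported cutoffs $\phi_e$, smooth away from the vertices, with $\phi_e=1$ near the open segment for $e$ and $\phi_e=0$ near the other open segments. Near each vertex let them be homogeneous of degree zero with sum $1$. We may take their $i$th derivatives to be $O(d^{-i})$ for $i\le2$, where $d$ is the distance to the vertices. Then $H=\sum\phi_eH_e$ has $D^2H=O(\delta)$ and generates $f$.
\end{proof}

\begin{lemma}\label{Seed}
There is a polygon $D$ with $0\in\lambda^{-1}D\subset\operatorname{int}D$ such that the annulus $E=D\setminus\operatorname{int}\lambda^{-1}D$ has vertices in $\cO$ and has a lift. The exterior of $D$ has a lift equal to the identity outside a bounded set.
\end{lemma}
\begin{proof}
Take a regular polygon centred at $0$ with many vertices. Approximate it by a polygon $D$ with vertices $z_i\in K$, in such a way that each conjugate polygon $D_\sigma$, with vertices $L_\sigma z_i$, also approximates it. Replacing $z_1$ by $(1+t)z_1$ changes $\sum z_i\wedge z_{i+1}$ by $t(z_0\wedge z_1+z_1\wedge z_2)$. So we can make this sum rational with some $t\in K_+$ that is small in all these planes. Now $D$ and the $D_\sigma$ have equal areas. Lemma \ref{Extension} gives maps $f_\sigma$ of the plane taking $D$ to $D_\sigma$, and these lift the exterior.

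Let $\Lambda=\operatorname{diag}(\sigma(\lambda),\sigma(\bar\lambda))$. Its determinant is $\beta$ and its entries exceed $1$ in modulus. Hence $\Lambda^{-1}D_\sigma\subset\operatorname{int}D_\sigma$, and the annulus between them has the same area as $E$. Use $f_\sigma$ on an outer collar of $E$ and $\Lambda^{-1}f_\sigma\lambda$ on an inner collar. Extend by a diffeomorphism in between, and correct its Jacobian away from smaller collars by Moser's theorem \cite{Mos}. Finally, rescale by an integer.
\end{proof}

Fix $\ell\ge3$ such that the lifts in Lemma \ref{Seed} have distortion at most $\ell-1$. Put $\theta_0=\pi/(100(|\Sigma|+1))$. The next lemma lowers distortion by a definite amount, which will pay for all rounding errors.

\begin{lemma}\label{Improve}
There are $c\in(0,\frac12)$ and a finite set $\Theta$ of directions, depending only on $\ell$ and $|\Sigma|$, with the following property. Let $(f_\sigma)$ be a lift of $T$ with distortion at most $\ell+c$ and edge distortion at most $\ell-c$, and let $\gamma>0$. Then there are periodic area-preserving homeomorphisms $h_\sigma$ of $T$, equal to the identity near the open edges and with $\|Dh_\sigma\|\le2$, such that the maps $\tilde f_\sigma=f_\sigma h_\sigma$ satisfy the following.
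\begin{enumerate}
\item Away from the vertices, they are piecewise smooth with respect to a periodic, locally finite family of interior segments, the \emph{creases}. These have directions in $\Theta$, and cross transversally and at most two at a time. There is no jump of the derivative across a crease near its ends.
\item $|s(D\tilde f_\sigma)|\le\ell-c+\gamma$ everywhere.
\item $|s(D\tilde f_\sigma)|\le\ell-2c$ near every crease, for every $\sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use one kind of perturbation. In orthonormal coordinates, let $H(X,y)=r^2\phi(X,y)\Psi(y/r)$. Here $0\le\phi\le1$ is smooth with compact support, and $\Psi,\Psi',\Psi''$ are bounded. For small $r$, the equations $X=x+H_y(X,y)$ and $Y=y-H_X(X,y)$ define a compactly supported area-preserving homeomorphism. Its derivative is within $O(r)$ of the shear $R_t$, where $t=\phi\Psi''(y/r)$.

The constants $a_1$, $a$, $\theta_1$ below are chosen small, in this order, depending only on $\ell$ and $|\Sigma|$. Let $\eta>0$ be arbitrarily small. Cover $T$, except for its vertices and a neighbourhood of the open edges on which the $f_\sigma$ are affine, by a periodic, locally finite family of interior squares. Choose them so that each $Q_{Df_\sigma}$ varies by at most $\eta$ near each square, the sides make angles at least $\theta_0$ with all the axes, and the sides are in general position. The sides cut the union of the squares into \emph{cells}.

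Fix $\sigma$. We describe the construction where $s>0$, and reverse signs on squares where $s\le0$ at the centre. The total change in $s$ will be less than $1$, so points with $|s|\le1$ need no attention.

First perturb along each side, with $\phi=1$ near that side. Take $\Psi$ smooth and compactly supported, with $\Psi''=a_1$ near $0$ and $-\eta\le\Psi''\le a_1$, or take its negative. Choose the sign that makes the linear term in \eqref{shear} negative. Treat the sides in turn, one periodic family at a time, with rapidly decreasing $r$. At most two perturbations are active at a point. Let $t$ be the sum of the positive parts of their amplitudes, measured with the chosen signs. They change $Q$ by $O(t+\eta)$ and lower $s$ by at least $c_0t-O(\eta)$, where $c_0>0$ is fixed. Near every side, $t\ge a_1$.

Next perturb in each cell, with still smaller $r$. Take $\Psi$ periodic with $\Psi''=\pm a$. Take $\phi$ compactly supported in the cell and equal to $1$ except where $t\ge a_1$. Take the direction within $\theta_1$ of the original negative axis. We can choose these directions from a fixed finite set $\Theta$, and distinct for distinct $\sigma$. By \eqref{shear}, and after decreasing $c_0$, the total change in $s$ is at most
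\[
-c_0t+Ca\phi(t+\theta_1)-c_0a^2\phi^2+O(\eta).
\]
Require $Ca\le c_0/2$, $a^2\le a_1/2$ and $C\theta_1\le c_0a/2$. Whether $\phi=1$ or $t\ge a_1$, the change is then at most $-c_0a^2/2+O(\eta)$.

Put $c=c_0a^2/10$. For small $\eta$ we get $|s|\le\ell-2c$ on all the squares. Off the squares, $|s|$ was at most $\ell-c$, and it ends at most $\ell-c+O(\eta)$. The derivative jumps only on the lines where $\Psi''$ does, within the support of $\phi$. Cover these sets by slightly longer segments inside the cell. Shifting the phases of the functions $\Psi$ removes triple crossings.
\end{proof}

\section{A finite family closed under subdivision}

\begin{definition}
Given $N$, a labelled polygon is \emph{admissible} if
\begin{itemize}
\item[(A1)] the vector of each edge with label $w$ has the form $\beta^iwe$, where $i\in\Z$, $e\in\cO$, $N\le|e|\le4\beta N$, and $\|(ye)'\|\le N$ for some $y\in\cY$;
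\item[(A2)] it has a lift with distortion at most $\ell$, edge distortion at most $\ell-c$, and $\|Df_\sigma\|\le2(\ell+1)C_\cY$.
\end{itemize}
\end{definition}

\begin{proposition}\label{Mesh}
For every $G$ and all sufficiently large $N$, there is a finite set $\cT$ of admissible polygons with the following property. Let $T$ be a labelled polygon satisfying (A1). Suppose it has a lift with distortion less than $\ell+c$, edge distortion at most $\ell-c$, and $\|Df_\sigma\|\le G$.

Then, for all small $\epsilon$, the complement of the vertices in $T$ has a periodic, locally finite, edge-to-edge subdivision into labelled polygons that induces the edge rule on $\partial T$. Each of these \emph{faces} is the image of a member of $\cT$ under a similarity with linear part in $\beta^\Z U$. For fixed $T$ and $\epsilon$, the diameter of a face is comparable to its distance from the vertices of $T$.
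\end{proposition}
\begin{proof}
We choose a large constant $B$, then $N$, and then $\epsilon$. Only $\epsilon$ may depend on $T$. Constants are independent of $T$, $N$ and $\epsilon$. The notation $o(\cdot)$ refers to $N\to\infty$, with $\epsilon$ small enough in terms of $N$ and $T$. All choices are made first near the vertices, periodically, and then on the compact remainder.

\smallskip\noindent\emph{Step 1: a horizontal surface.}
Precompose $f_\sigma$ with the time-one map of a small Hamiltonian that is locally constant near $\partial T$. This shifts $S_\sigma$ on the boundary components by arbitrary small constants. We can thus arrange that each point $(v,(L_\sigma v),(S_\sigma(v)))$, for $v$ a vertex, is the unprimed part of some $\hat v\in\Gamma_\infty$ over $v$, and that the edges lift to horizontal segments between the points $\hat v$. Now apply Lemma \ref{Improve} with $\gamma=1/N$.

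The primed part of the lifted boundary extends to a horizontal Lipschitz map $T\to\cN'$. To see this, cut $T$ into discs, map the cuts to horizontal polygonal paths using Lemma \ref{Rounding}, and apply Lemma \ref{Filling}. Precompose this map with a Lipschitz self-map of $T$ that collapses a neighbourhood of each vertex and acts on each edge by $g$. Together with the $\tilde f_\sigma$ and their primitives, this gives a horizontal map $\Phi:T\to\cN$. It is periodic with respect to the dilations about the points $\hat v$.

\smallskip\noindent\emph{Step 2: a mesh.}
Choose a Lipschitz function $r$ on $T$ that is positive off the vertices, homogeneous of degree one near them, and equal on each edge to the distance to the nearer endpoint. Put $\rho=B\epsilon r$. The intervals of the edge rule have length comparable to $\rho/B$. For small $\epsilon$, the ball of radius $10\rho(x)$ about $x$ meets at most one edge, or else at most two creases. On that ball $\rho$ is nearly constant, and so is $D\tilde f_\sigma$ on each side of the creases.

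Cover $T$ minus its vertices by the middle halves of squares of side $\rho$, evaluated at the centre, with bounded overlap of the squares. Take their directions from a fixed finite set. Choose them at angle at least $\theta_0$ from any nearby edge and, if there is no nearby crease, from the axes of all the $D\tilde f_\sigma$.

Now move the sides one at a time, parallel to themselves, by at most $\rho/100$. Each line has only boundedly many earlier nearby lines to consider, including edges and creases. So it can be kept a fixed multiple of $\rho$ away from their crossing points and from those parallel to it. Within $T$, the sides, creases and edges then form a graph whose vertices are at distance at least $c_1\rho$ from one another and from non-incident edges. The constant $c_1>0$ does not depend on $B$.

Delete any piece of a crease that has the same face on both sides. Such pieces occur only near the ends of creases, where the derivative does not jump. Slide each vertex on $\partial T$ to the nearest point of the edge rule. For large $B$, this at most halves $c_1$ and the angle bound $\theta_0$. Each face has diameter at most $2\rho$, and on it $D\tilde f_\sigma=A_\sigma+o(1)$ for some constant $A_\sigma\in SL_2(\R)$.

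\smallskip\noindent\emph{Step 3: rounding.}
Put $J(x)=\lceil\log_\beta(C_1N/\epsilon r(x))\rceil$. Lift each point $x$ of the edge rule to the point $\hat x=\hat v\cdot(x-v,0)$, where $v$ is the initial vertex of its edge. By (A1) and Lemma \ref{Edge}, $\hat x\in\Gamma_{J(x)}$ if $C_1$ is a large constant. For each interior vertex $x$ of the mesh, choose $\hat x\in\Gamma_{J(x)}$ with $\beta^{J(x)}(\Phi(x)^{-1}\hat x)$ in a fixed compact set.

Near a given edge or face, we measure after dilating by $\beta^J$, where $J$ is the largest value at its vertices. The values there differ by at most one. In these units, mesh edges have length comparable to $BN$, and intervals of the edge rule have length comparable to $N$. For $x\in\partial T$, Lemma \ref{Edge}(2) shows that $\Phi(x)^{-1}\hat x$ is a vector in $V'$ of norm at most $C_2N$, with $C_2$ independent of $B$. The primed part of $\Phi(x)^{-1}\Phi(z)$ is $o(1)$ for $x,z$ in one face. This holds because $\Phi$ is horizontal and Lipschitz, $\beta$ is a Perron number, and $J\to\infty$ as $\epsilon\to0$.

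Consider an interior mesh edge from $x$ to $z$, with vector $d$. At most one of its ends is on $\partial T$. By horizontality, $\hat x^{-1}\hat z=(v,t)\in\Gamma$, where
\[
v_0=d+o(N),\qquad v_\sigma=A_\sigma d+o(N),\qquad\|v'\|\le C_3N,\qquad t=o(N^2).
\]
Here $C_3$ is independent of $B$, and $A_\sigma$ may be taken from either adjacent face. Choose $p$ with $2N\le|d|/p\le3N$, so that $p\asymp B$. Lemma \ref{Rounding} joins $\hat x$ to $\hat z$ by horizontal steps $e_1,\dots,e_p\in\cO$. If $B$ and then $N$ are large, these satisfy
\begin{equation}\label{new}
e_i=d/p+o(N),\qquad L_\sigma e_i=A_\sigma e_i+o(N),\qquad\|e_i'\|\le N/C_\cY^2 .
\end{equation}
Replace the mesh edge by this broken line, and give its steps the label $1$. The graph stays embedded, so this defines the subdivision.

\smallskip\noindent\emph{Step 4: lifts of the faces.}
Fix a face and $\sigma$. For each edge $e$ of the face we find $A_e=A_\sigma+o(1)$ in $SL_2(\R)$ with $A_ee=L_\sigma e$ and $|s(A_e)|\le\ell-c$.

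If $e\subset\partial T$, take the derivative of $f_\sigma$ along that edge. Otherwise \eqref{new} provides a matrix satisfying all but the last condition. Near a crease, the last condition follows from Lemma \ref{Improve}(3). Elsewhere it fails by at most $o(1)$, by Lemma \ref{Improve}(2). In that case the direction of $e$ is bounded away from the axes, so by \eqref{shear} a shear of size $o(1)$ along $e$ restores it.

The boundary of the face lifts to closed horizontal paths in $\cN$. Hence the affine maps with linear parts $A_e$, and their primitives, agree at the vertices. Translate a vertex to the origin, scale by $1/N$, compose with $A_\sigma^{-1}$, and apply Lemma \ref{Extension}, whose constant $C_0$ does not depend on $N$. We obtain a lift with derivative $A_\sigma+o(1)$. Its distortion is at most $\ell-c+o(1)\le\ell$, and its edge distortion is at most $\ell-c$.

\smallskip\noindent\emph{Step 5: normalization.}
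A face meets at most one edge of $T$. Let $y\in\cY$ be the element given by (A1) for that edge, or $y=1$ if there is none. Let $y_*\in V^1$ have $\C$-component $1$ and primed part $y'$. Choose its $\sigma$-components to be the diagonal matrices that equalize the lengths of the rows of $A_\sigma$. Then $\|(y_*)_\sigma A_\sigma\|\le\ell+1$. Choose $u=y_*z\in U$ with $z\in\cY$, and multiply the face by $u$.

Now (A2) holds. Condition (A1) holds for the edges in $\partial T$, using $z^{-1}\in\cY$. It holds for the other edges by \eqref{new}, using $1\in\cY$. The norm of $u$ is bounded in terms of $G$. So, after translating one vertex to $0$, we have an admissible polygon whose vertices lie in $\cO$ and have norm at most $CN$ in $V$. Let $\cT$ be the finite set of all such polygons.
\end{proof}

\section{Construction of the tiling}

Label the edges of $D$ by $1$ and orient them. Transport these data to $\lambda^{-1}D$. For large $N$, the edges of $E$ satisfy (A1). Indeed, if $e\in\cO$ is fixed and $|\beta^ie|\in[N,\beta N]$, then $\|(\beta^ie)'\|=o(N)$.

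\begin{lemma}\label{Plant}
There is $G$, independent of $N$, such that every admissible polygon $T$ contains in its interior a copy $z+\beta^{-i}D$ whose complement satisfies the hypotheses of Proposition \ref{Mesh}. The annulus $E$ satisfies them too.
\end{lemma}
\begin{proof}
By the density of $\cO[1/\beta]$ in $\C\oplus(\R^2)^\Sigma$, a small Hamiltonian perturbation gives an interior point $z\in\cO[1/\beta]$ with $f_\sigma(z)=L_\sigma z$ for all $\sigma$.

Join $Df_\sigma(z)$ to $I$ by a path in $\{|s|<\ell+c\}$: first make the rows orthogonal by a row operation, then equalize their lengths, and then rotate. The path is bounded independently of $T$ and $N$. If $A$ is close to $Df_\sigma(z)$, we can make $f_\sigma$ affine near $z$ with derivative $A$, by cutting off the generating function of $A^{-1}f_\sigma$ centred at $z$. This fixes $f_\sigma(z)$, and changes $Df_\sigma$ only slightly and only on a small disc. Repeat this along the path on nested discs. After finitely many steps, $f_\sigma(z+x)=L_\sigma z+x$ for small $x$.

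Now insert a small copy of the exterior lift from Lemma \ref{Seed}. The distortion stays below $\ell+c$, and on the new edges it is at most $\ell-1$. The assertion about $E$ follows from the choice of $\ell$.
\end{proof}

\begin{proof}[Proof of sufficiency in Theorem \ref{Main}]
Fix $G$, $N$ and $\cT$ as above. Plant a copy of $D$ in each $T\in\cT$. Call its complement a \emph{chamber}, and call $E$ a chamber too. Subdivide these finitely many chambers by Proposition \ref{Mesh}, with a single $\epsilon$. Identify each face with a member of $\cT$, periodically.

For each vertex $v$ of a chamber, let the \emph{corner} $C_v$ be the union of $v$ and the faces meeting a small disc about $v$. It is a polygon. We obtain a finite system of subdivision rules:
\begin{itemize}
\item $D$ consists of $\lambda^{-1}D$ and $E$;
\item $E$ consists of its corners and finitely many faces;
\item $T\in\cT$ consists of a copy of $D$, corners, and finitely many faces;
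\item $C_v$ consists of its image under the homothety of ratio $\beta^{-1}$ about $v$, and finitely many faces.
\end{itemize}
All the ratios lie in $|\lambda|^\Z$. Applying the rules to $\bigcup_n\lambda^nD=\C$ gives a $\lambda$-invariant hierarchy of \emph{pieces}. Each piece is marked by a similarity from its prototype.

As tiles we take the pieces of area at most $1$ whose parents have area greater than $1$. An isometry between tiles preserves types if it respects the markings. The areas of tiles are bounded below, so there are finitely many types. If $X$ is a tile, then $\lambda X$ is a piece whose parent has area greater than $1$. It is therefore a union of tiles, in a way determined by the type of $X$. Every piece contains a similar copy of $D$, and hence copies of all smaller sizes in $|\lambda|^\Z$. So every sufficiently large ball contains a congruent copy of the tiled polygon $\lambda^nD$. It remains to prove finite local complexity. For this it suffices to show that intersecting pairs of tiles have finitely many relative positions.

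Let generation $0$ consist of the faces of the annuli $\lambda^nE$, $n\in\Z$. Inside a face of generation $t$, let generation $t+1$ consist of the faces of its chamber and of the annuli that fill its copy of $D$. Because of the common edge rule, induction shows that the faces of one generation meet edge to edge. It also shows that the faces of that generation which meet a given face cover a neighbourhood of it. Call their union its \emph{star}. Since $\cT$ is finite, there are finitely many stars up to similarity.

Call a point of a star \emph{singular} if it lies in no face of the next generation. These points are the centres of the planted copies of $D$ and the vertices of the chambers, including the annuli. Near a centre, the hierarchy is invariant under multiplication by $\lambda$ about it. Near a vertex, it is invariant under the homothety of ratio $\beta$.

Let tiles $Y$ and $Y'$ meet at $x$. Fix $C$ so large that, if a face has area greater than $C$, then all the faces in its star have area greater than $1$. Among the faces of area greater than $C$ that contain $x$, take one of the latest generation, and consider its star. If there is no such face, use a large $\lambda^nD$ in place of the star. Then $Y$ and $Y'$ are pieces of the star. Any face of the next generation containing $x$ has area at most $C$. By the last assertion of Proposition \ref{Mesh}, $x$ is within a bounded distance of a singular point.

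Rescale the star to be one of a finite list. Then $Y$ and $Y'$ have diameters comparable to some $\delta$, and lie within $O(\delta)$ of a singular point. While the pair lies in a small fixed neighbourhood of a centre, expand it by $\lambda$ about that centre. Afterwards, either $\delta$ is bounded below, or the pair is within $O(\delta)$ of one of finitely many vertices. In the second case, expand by $\beta$ about that vertex until $\delta$ is bounded below. The stars in our list contain only finitely many pieces whose diameters exceed a given positive number. Hence there are finitely many pairs $(Y,Y')$ up to similarity, and so up to congruence.
\end{proof}

\end{document}
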